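\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\sm}{\setminus}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{A short proof of the cork theorem for diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

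\begin{abstract}
We give a short proof of the diffeomorphism cork theorem of Krushkal, Mukherjee, Powell, and Warren, which makes no use of pseudo-isotopy theory. The proof also removes their hypothesis that one stabilization suffices. It follows that every exotic diffeomorphism of a compact simply-connected 4-manifold is smoothly isotopic to one supported on a contractible submanifold.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to show, by elementary means, that a stably trivial diffeomorphism of a simply-connected 4-manifold can be pushed into a contractible submanifold.

Throughout, $X$ is a compact, simply-connected, smooth 4-manifold. Diffeomorphisms and isotopies fix the boundary pointwise, and isotopies are smooth unless we say otherwise. A diffeomorphism $f$ of $X$ is \emph{supported on} a codimension zero submanifold $C$ if it is the identity on $X \sm \mathring{C}$. It is \emph{$n$-stably isotopic to $\Id$} if $f \# \Id$ is isotopic to the identity of $X \#^n S^2 \times S^2$. It is \emph{exotic} if it is isotopic to $\Id$ topologically but not smoothly.

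Curtis--Freedman--Hsiang--Stong \cite{CFHS} and Matveyev \cite{Mat} showed that $h$-cobordant simply-connected 4-manifolds differ only in a contractible piece. Krushkal, Mukherjee, Powell, and Warren found the counterpart for diffeomorphisms \cite[Theorem~1.1]{KMPW}. Their result is the case $n=1$ of the theorem that we prove.

\begin{theorem}[Diffeomorphism cork theorem]\label{thm:main}
Suppose that a diffeomorphism $f \colon X \to X$ is $n$-stably isotopic to $\Id$ for some $n \geq 1$. Then $f$ is isotopic, relative to $\partial X$, to a diffeomorphism supported on a compact, contractible, codimension zero submanifold $C \subseteq X$.
\end{theorem}

We also obtain, for all $n$, the two refinements of \cite[Theorem~4.2]{KMPW}: one $C$ serves for finitely many diffeomorphisms, and $C$ needs no handles of index above two. See Theorem~\ref{thm:full}.

For $n>1$, the support found in \cite[Theorem~1.4]{KMPW} has the homotopy type of a wedge of at most $n(n-1)$ two-spheres, and it was left open there whether the spheres can be eliminated. It is known that a diffeomorphism of $X$ that is topologically isotopic to $\Id$ is $n$-stably isotopic to $\Id$ for some $n$ \cite{Kre,Qui,CH,Sae,OP,Gab,GGHKP}; the deduction from these sources is set out in \cite[Theorem~2.5]{KMPW}. We use this fact only for the following consequence.

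\begin{corollary}
Every exotic diffeomorphism of $X$ is isotopic to one supported on a compact, contractible submanifold.
\end{corollary}

This applies to the Dehn twist along the neck of $K3 \# K3$, which is exotic \cite{KM} and is not 1-stably isotopic to $\Id$ \cite{Lin}. So \cite[Question~1.5]{KMPW} has a positive answer.

The proof in \cite{KMPW} converts the stable isotopy into a one-eyed pseudo-isotopy by a theorem of Gabai \cite{Gab}, arranges Quinn's arc condition \cite[\S4]{Qui}, and deforms a Cerf family so as to confine it to the Quinn core. We need none of these steps. Our tools are general position, isotopy extension, the disc theorem, handle decompositions, and finger and Whitney moves, all in dimension four.

Here is the idea. The manifold $M = X \#^n S^2 \times S^2$ contains two dual systems of spheres $A$ and $B$, and surgery on either gives back $X$. Thus an isotopy in $M$ that avoids one of the systems is an isotopy in $X$. After changing $A$ to a system $A'$ by standard finger moves, we factor
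\[ f \# \Id = b \circ a, \]
where $a$ is the end of an isotopy preserving $A'$, and $b$ is the end of an isotopy preserving $B$. To follow these isotopies in $X$ we must switch twice between the two surgeries, and each switch is possible away from a set of Whitney discs. We choose the two sets so that together they create no second homology. For this, the first set ignores $A'_i \cap B_j$ for $i<j$, and the second ignores it for $i>j$.

\begin{remark}
Several ideas come from earlier work. Localizing near a union of spheres and Whitney discs is the strategy of \cite{KMPW}, after \cite{CFHS,Mat}. Section~\ref{sec:thin} repeats, for completeness, the handle argument of \cite{CFHS} and the merging argument of \cite[Theorem~4.2]{KMPW}; compare \cite{MS}. Placing finger moves before Whitney moves is due to Quinn \cite[\S4]{Qui}, and diffeomorphisms were studied through loops of spheres in \cite{Gay,KK,Gab}. The chain of discs in Section~\ref{sec:proof} is the immersed arc condition of Gabai--Gay--Hartman \cite{GGH}, a weak form of Quinn's condition that they achieve by switching discs. That one-sided intersections do not obstruct cancellation is used in \cite[Lemma~6.2]{KMPW}, and finger discs of type $(i,j)$ are paired with Whitney discs of type $(j,i)$ in the cross term of the invariant of \cite{GGH}. What we add is the direct passage from a factorization to a localization, and the use of two opposite triangular systems to remove the second homology. We do not reprove the statement about pseudo-isotopies in \cite[Theorem~4.1]{KMPW}.
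\end{remark}

\subsubsection*{Organization}
Section~\ref{sec:surgery} compares the two surgeries. Section~\ref{sec:structure} proves the factorization and constructs Whitney discs. Section~\ref{sec:thin} provides contractible submanifolds, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\section{Surgery on triangular systems of spheres}\label{sec:surgery}

\subsection{The two surgeries}
Let $f$ be as in Theorem~\ref{thm:main}. After an isotopy, $f$ is the identity near a 4-ball $D \subseteq \mathring{X}$. Let $N$ be $\#^n S^2 \times S^2$ with an open ball removed, and write
\[ M := (X \sm \mathring{D}) \cup N, \qquad F := f \# \Id \colon M \to M. \]
Thus $F$ is the identity on $N$, and by hypothesis $F$ is isotopic to $\Id_M$. Let $A_i, B_i \subseteq \mathring{N}$ be the spheres $\pt \times S^2$ and $S^2 \times \pt$ of the $i$th summand, oriented so that $A_i \cdot B_i = 1$. Put $A := \bigcup A_i$ and $B := \bigcup B_i$.

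A \emph{system} $\Sigma$ in a 4-manifold $T$ is an ordered collection of disjointly embedded 2-spheres in $\mathring{T}$ with trivial normal bundles. We write $T_\Sigma$ for the result of surgery on $\Sigma$, and view it as $T \sm \Sigma$ with one circle added for each sphere.

Let $A' = u(A)$ be transverse to $B$, where $u$ is a diffeomorphism supported in $\mathring{N}$. We will specify $u$ in Section~\ref{sec:structure}. Surgery on $A'$ or on $B$ turns $\#^n S^2 \times S^2$ into $S^4$, so by the disc theorem $N_{A'} \cong D \cong N_B$ relative to the boundary. This identifies both $M_{A'}$ and $M_B$ with $X$, and gives open embeddings
\[ e_{A'} \colon M \sm A' \to X, \qquad e_B \colon M \sm B \to X \]
that are the identity on $X \sm \mathring{D}$. Since $F|_N$ and $f|_D$ are identity maps,
\begin{equation}\label{eq:intertwine}
e_B \circ F = f \circ e_B.
\end{equation}

\subsection{Cancellation}

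\begin{lemma}\label{lem:cancel}
Let $\Sigma$ and $\Sigma'$ be transverse systems of $n$ spheres in a compact 4-manifold $T$. Suppose that each $\Sigma_i \cap \Sigma'_i$ is one point, and that $\Sigma_i \cap \Sigma'_j$ is empty either for all $i>j$ or for all $i<j$. Then there is a diffeomorphism $T_\Sigma \cong T_{\Sigma'}$ that is the identity near $\partial T$, and $T$ is obtained from $T_{\Sigma'}$ by $n$ connected sums with $S^2 \times S^2$.
\end{lemma}

\begin{proof}
For $n=1$, a regular neighborhood of $\Sigma_1 \cup \Sigma_1'$ is a punctured $S^2 \times S^2$. As above, surgery on either sphere turns it into the same 4-ball relative to the boundary. This gives both claims.

In general we may reverse the order if necessary, and so assume that $\Sigma'_1$ misses $\widehat{\Sigma} := \Sigma_2 \cup \dots \cup \Sigma_n$. Put $\widehat{\Sigma}' := \Sigma'_2 \cup \dots \cup \Sigma'_n$. The systems $\widehat{\Sigma}$ and $\widehat{\Sigma}'$ survive in $T_{\Sigma'_1}$, where they satisfy the hypothesis. The case $n=1$ and induction give
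\[ T_\Sigma = (T_{\widehat{\Sigma}})_{\Sigma_1} \cong (T_{\widehat{\Sigma}})_{\Sigma'_1} = (T_{\Sigma'_1})_{\widehat{\Sigma}} \cong (T_{\Sigma'_1})_{\widehat{\Sigma}'} = T_{\Sigma'}. \]
The second claim follows by the same induction, since $T \cong T_{\Sigma'_1} \# S^2 \times S^2$.
\end{proof}

Whitney discs for $A'$ and $B$ will always be framed and embedded, with interiors disjoint from $A' \cup B$.

\begin{definition}
A \emph{lower set} is a collection of disjoint Whitney discs that pairs all but one point of each $A'_i \cap B_i$, all points of $A'_i \cap B_j$ for $i>j$, and no other points. An \emph{upper set} is defined in the same way with $i<j$.
\end{definition}

For $n=1$ both terms just mean a complete set of Whitney discs. If $V$ is a lower or upper set and $T$ is a regular neighborhood of a complex containing $A' \cup B \cup V$, then the Whitney moves along $V$ take place in $\mathring{T}$. Hence the conclusions of Lemma~\ref{lem:cancel} hold for $A'$ and $B$ in $T$.

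\subsection{Switching between the surgeries}
Let $Z \subseteq M$ be a compact codimension zero submanifold containing $\partial M$. Embeddings of $Z$ in $M$ or $X$ are required to be the identity on $\partial M = \partial X$, and $\simeq$ denotes isotopy through such embeddings.

\begin{lemma}\label{lem:switch}
Let $V \subseteq \mathring{N}$ be a lower or upper set, and let $\jmath \colon Z \to M$ be an embedding whose image misses $A' \cup B \cup V$. Then $e_{A'} \circ \jmath \simeq e_B \circ \jmath$.
\end{lemma}

\begin{proof}
Choose a regular neighborhood $T \subseteq \mathring{N}$ of $A' \cup B \cup V$ that misses $\jmath(Z)$. Extend the diffeomorphism $T_{A'} \cong T_B$ by the identity to $M_{A'} \cong M_B$. Under our identifications this is a diffeomorphism $\theta$ of $X$, supported on $D$, with $\theta \circ e_{A'} \circ \jmath = e_B \circ \jmath$.

The complement of $e_{A'} \jmath(Z)$ is a nonempty open set, so there is an isotopy $h_t$ of $X$, with $h_0 = \Id$, that shrinks the ball $D$ into it. Then $h_t \theta h_t^{-1} \circ e_{A'} \circ \jmath$ is an isotopy from $e_B \circ \jmath$ to $e_{A'} \circ \jmath$.
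\end{proof}

\section{The structure of a stable isotopy}\label{sec:structure}

For a system $\Sigma$ in $M$, let $G(\Sigma)$ be the group of diffeomorphisms that are isotopic to $\Id_M$ through diffeomorphisms preserving $\Sigma$ setwise.

\subsection{Finger moves}
Let $\cT$ be the set of diffeomorphisms $g$ of $M$ such that $g(A)$ is transverse to $B$. For $g,h \in \cT$, write $g \sim h$ if $h \in G(B)\, g\, G(A)$.

If $g_t$ is a path in $\cT$, then $g_0 \sim g_1$. Indeed, isotopy extension for the transverse pair $(g_t(A),B)$ gives an isotopy $b_t$, starting at $\Id$ and preserving $B$, with $b_t g_0(A) = g_t(A)$. Then $g_0^{-1} b_t^{-1} g_t$ preserves $A$ for all $t$.

A \emph{finger move} for $g$ pushes $g(A)$ through $B$ along a guiding arc that joins them and otherwise misses both. Write $g \to h$ if $h \sim wg$, where $w$ is the end of the ambient isotopy of a finger move for $g$. This relation depends only on the classes of $g$ and $h$, because for $b \in G(B)$ and $a \in G(A)$ the conjugate $bwb^{-1}$ is a finger move for $bga$. We use two standard facts; see \cite[\S1]{FQ} and \cite[\S4]{Qui}.

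\begin{enumerate}[(i)]
\item\label{fact:generic} A generic path $g_t$ with endpoints in $\cT$ leaves $\cT$ only at finitely many births and deaths. At a birth at time $t_0$, there are local coordinates in which $B$ is $\R^2 \times 0$ and $g_t(A)$ is the graph of $(x,y) \mapsto (x^2 - (t-t_0), y)$, and then $g_{t_0 - \varepsilon} \to g_{t_0+\varepsilon}$. A death is a birth with time reversed.
\item\label{fact:arc} The class of $wg$ depends only on $g$ and the isotopy class of the guiding arc, whose ends may slide. In particular, if $M \sm (g(A) \cup B)$ is simply-connected, then all finger moves of $g(A_i)$ through $B_j$ give the same class, since homotopic arcs in a 4-manifold are isotopic.
\end{enumerate}

We recall why no framing appears in (\ref{fact:arc}). The model move in $\R^4$ pushes the plane $\{x_2=0,\, x_4=1\}$ down the $x_4$-axis through the plane $\{x_3=x_4=0\}$, and it can be chosen to commute with the reflections in $x_1,x_2,x_3$. An isotopy of charts for this model produces a path in $\cT$. Up to isotopy and these reflections, two charts around one arc differ by a twist in $\pi_1 SO(3)$. The twist is undone by rotating one end within its sheet, as $\pi_1 SO(2) \to \pi_1 SO(3)$ is onto.

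\subsection{The factorization}

\begin{construction}\label{con:model}
Fix parallel copies of all the $A_i$ and $B_i$. For each pair $(i,j)$ choose a chart $U_{ij} \cong \R^2 \times \R^2$ in $\mathring{N}$, disjoint from these copies and from the other charts, in which $B$ appears as $\R^2 \times 0 \subseteq B_j$ and $A$ appears as the graph of a map $\varphi \colon \R^2 \to \R^2$, contained in $A_i$. For $i=j$, take a small neighborhood of the point $A_i \cap B_i$, with $\varphi(z)=z$. For $i \neq j$, take a thin neighborhood of an arc from $A_i$ to $B_j$, with $\varphi$ a nonzero constant.

A compactly supported homotopy of $\varphi$ moves the graph by an isotopy, which extends to an ambient isotopy compactly supported in $U_{ij}$. There is always such a homotopy with one birth and no other tangency: in a small disc free of zeros, deform $\varphi$ without creating zeros until it is $(x^2+\varepsilon,y)$ near the center, and then make $\varepsilon$ negative. In each chart fix an infinite succession of these homotopies. For a matrix $k=(k_{ij})$ of nonnegative integers, let $u_k$ be the diffeomorphism of $M$ given by performing the first $k_{ij}$ of them in $U_{ij}$, for all $i$ and $j$.
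\end{construction}

\begin{proposition}\label{prop:factor}
There is a matrix $k$ such that, for $A' := u_k(A)$, we have $F = b \circ a$ with $a \in G(A')$ and $b \in G(B)$.
\end{proposition}

\begin{proof}
By (\ref{fact:generic}), a generic isotopy joins $\Id$ to $F$ by a finite zigzag of arrows. Suppose that $h \leftarrow g \to h'$ occurs in it, by finger moves $w$ and $w'$. By general position of the arcs and (\ref{fact:arc}), we may assume that $w$ and $w'$ have disjoint supports. Then we can replace this part of the zigzag by $h \to ww'g \leftarrow h'$. After finitely many replacements we reach
\begin{equation}\label{eq:zigzag}
\Id \to \dots \to g \leftarrow \dots \leftarrow F.
\end{equation}

For every $k$, the complement of $u_k(A) \cup B$ in $M$ is simply-connected: its fundamental group is normally generated by meridians, and these bound punctured parallel copies of the $A_i$ and $B_i$. Let $k^+$ be $k$ with its $(i,j)$ entry raised by one. By construction $u_k \to u_{k^+}$. Since $F$ is the identity on $N$, also $Fu_k(A) = u_k(A)$ and $Fu_k \to Fu_{k^+}$. By (\ref{fact:arc}), these are the only classes that a finger move of the $i$th sphere through $B_j$ can produce from $u_k$ and from $Fu_k$.

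Starting with $u_0 = \Id$, induction along the two halves of \eqref{eq:zigzag} gives $u_k \sim g \sim Fu_{k'}$ for some $k$ and $k'$. Counting the points of $g(A_i) \cap B_j$ shows that $k=k'$. Hence $Fu_k = b u_k a_0$ with $b \in G(B)$ and $a_0 \in G(A)$. Take $a := u_k a_0 u_k^{-1}$.
\end{proof}

From now on $A'$, $a$, and $b$ are as in Proposition~\ref{prop:factor}.

\subsection{Whitney discs with a prescribed pairing}

\begin{lemma}\label{lem:discs}
Suppose we are given disjoint pairs of points of $A' \cap B$, each consisting of two points of opposite sign in a single $A'_i \cap B_j$. Then they are paired by disjoint Whitney discs in $\mathring{N}$.
\end{lemma}

\begin{proof}
We work in one chart $U_{ij}$ at a time. There $A'$ is the graph of a map $\varphi$, and $A'_i \cap B_j$ is the zero set of $\varphi$. Join the given pairs by disjoint arcs in $\R^2$ that contain no other zeros. Let $\alpha \colon [-1,1] \to \R^2$ be one of the arcs. The zeros are nondegenerate, so $\varphi(\alpha(s)) = (1-s^2)v(s)$ with $v$ smooth and nowhere zero. Then
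\[ V_\alpha := \{ (\alpha(s), r\,v(s)) \mid -1 \leq s \leq 1,\ 0 \leq r \leq 1-s^2 \} \]
is an embedded bigon with one side on $B$, one side on $A'$, and interior disjoint from both. Disjoint arcs give disjoint bigons.

It remains to check the framing. Let $\nu$ and $\mu$ be the quarter turns of $\alpha'$ in the first factor and of $v$ in the second. They trivialize the normal bundle of $V_\alpha$. In this bundle, $B$ determines the line spanned by $\nu$ along its side, and $A'$ determines the line spanned by $\nu + c(s)\mu$ along its side, where $c\mu$ is the component of $d\varphi(\nu)$ perpendicular to $v$. At $s=\pm 1$ we have $d\varphi(\alpha') = \mp 2v$, so $\det d\varphi$ has the sign of $\mp c(\pm 1)$. The two zeros have opposite signs, so $c(-1)$ and $c(1)$ have the same sign. Choose a nowhere zero function $\tilde{c}$ on $[-1,1]$ that agrees with $c$ at $\pm1$.

Consider the section equal to $\nu$ on the $B$ side and to $\nu + (c-\tilde{c})\mu$ on the $A'$ side. It is tangent to $B$ along the first side and nowhere tangent to $A'$ along the second, so it represents the Whitney framing. Its $\nu$-coordinate is identically $1$, so it extends over $V_\alpha$ without zeros.
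\end{proof}

\section{Enlarging to a contractible submanifold}\label{sec:thin}

Call a nonempty, compact, codimension zero submanifold $S \subseteq \mathring{X}$ \emph{thin} if it is built from handles of index at most two, $H_2(S;\Z)=0$, and each component has free fundamental group.

\begin{lemma}\label{lem:engulf}
Let $S_1,\dots,S_m$ be thin. After moving each $S_i$ by its own isotopy of $X$, they all lie in a compact, contractible submanifold $C \subseteq \mathring{X}$ built from handles of index at most two.
\end{lemma}

\begin{proof}
Each $S_i$ is a regular neighborhood of a 2-complex. Move these complexes so that they meet only in transverse double points in the interiors of 2-cells, and shrink each $S_i$ into a regular neighborhood $S$ of their union. Up to homotopy, $S$ is $\bigsqcup S_i$ with edges attached, so it is thin.

The exterior of $S$ is connected, so $X$ has a handle decomposition relative to $S$ with no 0-handles. Add all of its 1-handles to $S$. Now $S$ is thin and connected. Since $S$ is built from $\partial S$ with handles of index at least two, $\partial S$ is connected and $\pi_1(\partial S) \to \pi_1(S)$ is onto.

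Let $x_1,\dots,x_r$ be a free basis of $\pi_1(S)$. As $\pi_1(X)=1$, each $x_\ell$ is a product of conjugates of the attaching circles of the 2-handles of $X$ relative to $S$, and of their inverses. For each factor in this product take a new parallel copy of the core of the corresponding 2-handle. Join these copies to a small disc in $\partial S$ by bands in $\partial S$ that follow the conjugating elements, with a half twist where the exponent requires it. The cores of the bands are arcs in a 3-manifold, so all the bands can be chosen disjoint from each other and, apart from their ends, from the boundaries of all the discs. Push the interiors of the bands and small discs off $S$. We obtain $r$ disjoint, properly embedded discs in $X \sm \mathring{S}$, whose boundaries are freely homotopic in $S$ to $x_1,\dots,x_r$.

Let $C$ be $S$ together with neighborhoods of these discs, which are 2-handles. Then $C$ is simply-connected, has the homotopy type of a 2-complex, and has Euler characteristic $(1-r)+r=1$. Hence it is contractible.
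\end{proof}

\section{A cork theorem for stably trivial diffeomorphisms}\label{sec:proof}

\begin{proposition}\label{prop:thin}
If $f$ is $n$-stably isotopic to $\Id$, then $f$ is isotopic to a diffeomorphism supported on a thin submanifold.
\end{proposition}

\begin{proof}
Write $F = b\circ a$ as in Proposition~\ref{prop:factor}. Note that $a = b^{-1}F$ preserves each $B_j$, as well as each $A'_i$.

\smallskip
\emph{The discs.}
Since $A'_i \cdot B_j = \delta_{ij}$, Lemma~\ref{lem:discs} provides an upper set $V^+ \subseteq \mathring{N}$. Then $W := a^{-1}(V^+)$ is also an upper set, although it need not lie in $N$. For each $i$, label the points of $A'_i \cap B_i$ as
\begin{equation}\label{eq:chain}
p_0,\ q_1,\ p_1,\ \dots,\ q_r,\ p_r,
\end{equation}
so that the $p_s$ are positive, the $q_s$ are negative, and $W$ pairs $q_s$ with $p_s$. Use Lemma~\ref{lem:discs} again to choose a lower set $V \subseteq \mathring{N}$ that pairs $p_{s-1}$ with $q_s$, for every $i$ and $s$. Perturb $V$, through lower sets, into general position with respect to $W$. Let $R$ be a regular neighborhood of the 2-complex
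\[ Q := A' \cup B \cup V \cup W, \]
and define
\[ Z := M \sm \mathring{R}, \qquad S := R_B \subseteq M_B = X. \]
Thus $e_B(Z) = X \sm \mathring{S}$.

\smallskip
\emph{Localizing $f$.}
Let $\iota \colon Z \to M$ be the inclusion. Then
\[ e_B\, \iota \ \simeq\ e_{A'}\, \iota \ \simeq\ e_{A'}\, a\, \iota \ \simeq\ e_B\, a\, \iota \ \simeq\ e_B\, b\, a\, \iota \ =\ f\, e_B\, \iota. \]
The first isotopy is Lemma~\ref{lem:switch}, since $Z$ misses $A' \cup B \cup V$. The second exists because $a \in G(A')$. The third is Lemma~\ref{lem:switch}, since $a(Z)$ misses $a(A' \cup B \cup W) = A' \cup B \cup V^+$. The fourth exists because $b \in G(B)$. The equality is \eqref{eq:intertwine}.

By isotopy extension, there is an isotopy $h_t$ of $X$ with $h_0=\Id$ and $h_1 = f$ on $e_B(Z)$. So $f$ is isotopic to $h_1^{-1} f$, which is supported on $S$.

\smallskip
\emph{The support is thin.}
Let $\Gamma$ be the graph with a vertex for each of the $2n$ spheres and an edge for each point of $A' \cap B$. Then $A' \cup B$ is homotopy equivalent to $\Gamma$ with a 2-sphere attached at each vertex. The spheres are simply-connected, so up to homotopy a Whitney disc is attached along the loop formed by the two edges that it pairs.

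The union of $\Gamma$ with these 2-cells, attached abstractly, collapses to a graph. Indeed, an edge from $A'_i \cap B_j$ with $i \neq j$ lies on exactly one cell, which comes from $V$ if $i>j$ and from $W$ if $i<j$. For $i=j$, the cells join consecutive edges in the list \eqref{eq:chain}, and can be collapsed in turn, starting from $p_0$. Finally, each intersection point of the interiors of $V$ and $W$ adds an edge, up to homotopy. So $R \simeq Q$ is homotopy equivalent to a graph with $2n$ two-spheres attached at vertices.

Since $R$ is a neighborhood of $A' \cup B \cup V$, Lemma~\ref{lem:cancel} shows that $R$ is obtained from $S$ by $n$ connected sums with $S^2 \times S^2$. Hence the components of $S$ have free fundamental groups, and $H_2(S;\Z) \oplus \Z^{2n} \cong \Z^{2n}$, so that $H_2(S;\Z)=0$. Moreover, $Q$ is a 2-complex containing $B$, so $R$ is built from a tubular neighborhood of $B$ by attaching handles of index at most two. Therefore $S$ is built from $n$ copies of $S^1 \times D^3$ by attaching the same handles. Thus $S$ is thin.
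\end{proof}

Theorem~\ref{thm:main} is the case $m=1$ of the following statement.

\begin{theorem}\label{thm:full}
Let $X$ be a compact, simply-connected, smooth 4-manifold. For $i=1,\dots,m$, let $f_i$ be a boundary fixing diffeomorphism of $X$ that is $n_i$-stably isotopic to $\Id$ for some $n_i \geq 1$. Then there is a compact, contractible, codimension zero submanifold $C \subseteq \mathring{X}$, built from $0$-, $1$-, and $2$-handles, such that each $f_i$ is isotopic relative to $\partial X$ to a diffeomorphism supported on $C$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:thin}, we may assume that $f_i$ is supported on a thin submanifold $S_i$. Lemma~\ref{lem:engulf} provides $C$ and diffeomorphisms $h_i$, isotopic to $\Id$, with $h_i(S_i) \subseteq C$. Then $h_i f_i h_i^{-1}$ is isotopic to $f_i$ and is supported on $C$.
\end{proof}

\end{document}
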